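\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\title[The kinetic Sobolev inequality at $p=1$]{The kinetic Sobolev inequality at $p=1$ and Lorentz embeddings for H\"ormander vector fields with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endpoint kinetic Sobolev inequality
\[
\|f\|_{L^{\frac{4d+2}{4d+1},1}(\R^{1+2d})}
\le C\,\|\nabla_v f\|_{L^1}^{\frac{3d+1}{4d+2}}\,\|S\|_{L^1}^{\frac{d+1}{4d+2}}
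\quad\text{when}\quad
(\partial_t+v\cdot\nabla_x)f=\dv_v S,
\]
in every dimension $d\ge1$ and with the optimal Lorentz space. It follows from a local embedding for arbitrary smooth H\"ormander vector fields with a drift. We also obtain the critical transfer of regularity to the variable $x$ for $L^1$ data. Truncation is not available for these estimates. We replace it by a Poincar\'e-type inequality that ignores the data on sets with small projections.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The regularity theory of kinetic Fokker--Planck equations with rough coefficients rests on a Sobolev inequality adapted to free transport. Let $Y=\partial_t+v\cdot\nabla_x$, where $(t,x,v)\in\R^{1+2d}$, and let $Q=4d+2$. If $1<p<Q$, then
\begin{equation}\label{Lp}
\|f\|_{L^{Qp/(Q-p)}}\le C\bigl(\|\nabla_vf\|_{L^p}+\|S\|_{L^p}\bigr)
\end{equation}
for all smooth, compactly supported $f$ and $S$ such that
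\begin{equation}\label{kin}
Yf=\dv_vS .
\end{equation}
For $p=2$ the quantity on the right goes back to H\"ormander \cite{H}; see also \cite{AAMN}. Pascucci and Polidoro \cite{PP} obtained the gain of integrability for solutions from Kolmogorov's fundamental solution, and Golse, Imbert, Mouhot and Vasseur \cite{GIMV} obtained a gain by velocity averaging. Dietert, Mouhot, Niebel and Zacher \cite{DMNZ} reached the critical exponent by integrating along trajectories. Auscher and Niebel \cite{AN} developed the $L^p$ theory for $1<p<\infty$.

For the full gradient on $\R^n$ the Sobolev inequality also holds at $p=1$, by Gagliardo \cite{G} and Nirenberg \cite{N}, and Alvino \cite{A} showed that its target is then the Lorentz space $L^{n/(n-1),1}$. The case $p=1$ was settled for H\"ormander vector fields without drift in \cite{CDG,FGW}. The standard method is to prove a weak-type estimate and to apply it to truncations of $f$.

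This method fails for \eqref{Lp}. The fundamental solution expresses $f$ in terms of $S-\nabla_vf$ through a kernel of homogeneous degree $1-Q$, so it does give an estimate in $L^{Q/(Q-1),\infty}$. A truncation $\beta(f)$, however, satisfies
\[
Y\beta(f)=\dv_v\bigl(\beta'(f)S\bigr)-\beta''(f)\,S\cdot\nabla_vf ,
\]
and the last term contains the product of two functions that are only integrable. The embeddings of Garofalo and Tralli \cite{GT} and of Pascucci and Pesce \cite{PPe} concern other spaces, defined by integrals of differences of $f$, which do decrease under truncation. Condition \eqref{kin} with a measure $S$ is the one that arises, for example, in the kinetic formulation of Burgers' equation \cite{LPT}.

Truncation is also unavailable for vector differential operators, for which strong $L^1$ estimates were found by Bourgain and Brezis \cite{BB} and characterized by Van Schaftingen \cite{VS}. That theory has been extended to stratified groups \cite{VSY} and to anisotropic dilations of $\R^n$ \cite{St}. Neither setting contains \eqref{kin}: the field $Y$ has variable coefficients, and it is not generated by the fields $\partial_{v_i}$. To our knowledge the case $p=1$ of \eqref{Lp} has remained open, even on the Lebesgue scale.

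\medbreak

Our first result settles this case, with the Lorentz improvement. We denote by $\|\cdot\|_\M$ the total variation of a measure.

\begin{theorem}\label{thm_kin}
Let $d\ge1$ and $Q=4d+2$. There is a constant $C$ with the following property. If $f\in L^1(\R^{1+2d})$, if $\nabla_vf$ and $S$ are finite $\R^d$-valued measures, and if \eqref{kin} holds in the sense of distributions, then
\[
\|f\|_{L^{\frac{Q}{Q-1},1}(\R^{1+2d})}
\le C\,\|\nabla_vf\|_{\M}^{\frac{3d+1}{4d+2}}\,\|S\|_{\M}^{\frac{d+1}{4d+2}} .
\]
\end{theorem}

No smaller rearrangement-invariant Banach space can stand on the left; see Section~\ref{sec_kin}. By H\"older's inequality in Lorentz spaces, Theorem~\ref{thm_kin} contains the Hardy inequality
\[
\int_{\R^{1+2d}}\frac{|f(t,x,v)|}{|t|^{1/2}+|x|^{1/3}+|v|}\dif t\dif x\dif v
\le C\bigl(\|\nabla_vf\|_\M+\|S\|_\M\bigr).
\]

\medbreak

The proof uses no group structure, and it applies to every operator $X_0+X_1^2+\dots+X_m^2$ of H\"ormander type. Let $X_0,\dots,X_m$ be smooth real vector fields on an open set $\Omega\subset\R^n$ whose iterated commutators span $\R^n$ at each point. The fields themselves count as commutators. Give the drift $X_0$ degree $2$, the fields $X_1,\dots,X_m$ degree $1$, and a commutator the sum of the degrees of its entries. The \emph{homogeneous dimension} $Q(x)$ is the least sum of the degrees of $n$ commutators that are linearly independent at $x$. We write $X^*\psi=-\dv(\psi X)$.

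\begin{theorem}\label{thm_hor}
Let $n\ge2$, let $K\subset\Omega$ be compact and let $Q=\max_{x\in K}Q(x)$. There is a constant $C$ with the following property. If $f\in L^1(\Omega)$, if $X_1f,\dots,X_mf$ and $S_0,\dots,S_m$ are finite measures on $\Omega$, and if
\begin{equation}\label{drift}
X_0f=S_0+\sum_{\alpha=1}^mX_\alpha^*S_\alpha ,
\end{equation}
then
\begin{equation}\label{main}
\|f\|_{L^{\frac{Q}{Q-1},1}(K)}\le C\Bigl(\|f\|_{L^1(\Omega)}+\sum_{\alpha=1}^m\|X_\alpha f\|_\M+\sum_{\alpha=0}^m\|S_\alpha\|_\M\Bigr).
\end{equation}
\end{theorem}

This covers Kolmogorov operators of any step, heat operators on Carnot groups, and the stationary operator $v\cdot\nabla_x$, for which $Q(x)$ is not constant.

The argument gives regularity as well as integrability. For $p>1$, the right-hand side of \eqref{Lp} controls one third of a derivative in $x$, by the work of Bouchut \cite{B}; see also \cite{AN,Ni}. For measure data we obtain the following scale-invariant estimate, in which
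\[
\omega_p(f,r)=\sup_{h\in\R^d,\ |h|\le r^3}\|f(t,x+h,v)-f(t,x,v)\|_{L^p(\R^{1+2d})}.
\]

\begin{theorem}\label{thm_reg}
Let $f$, $S$ and $Q$ be as in Theorem~\ref{thm_kin}, let $1<p<\frac{Q}{Q-1}$ and let $s=1-Q(1-\frac1p)$. Then
\[
\int_0^\infty\frac{\omega_p(f,r)}{r^{s}}\frac{\dif r}{r}\le C_{d,p}\bigl(\|\nabla_vf\|_\M+\|S\|_\M\bigr).
\]
\end{theorem}

By Minkowski's integral inequality, the same bound holds for $\|(-\Delta_x)^{s/6}f\|_{L^p}$.

One step of the proof is a compactness argument, so the constants are not explicit.

\begin{question}
What is the best constant in Theorem~\ref{thm_kin}, and is it attained?
\end{question}

The difficulty at $p=1$ is that a concentrated part of the data is seen at many scales and must not be charged at each of them. We show that at scale $r$ one may delete the data on any family of balls whose radii sum to at most $\varepsilon r$. If we delete as much mass as possible, what remains can be summed over the scales. Projections along the directions of differentiation were used to prove Lorentz embeddings by Fournier \cite{F} and, for nonorthogonal directions, by Spector and Van Schaftingen \cite{SVS}. We apply them to the deleted set rather than to the level sets of $f$. Our summation is a metric analogue of the rearrangement estimates of Fournier \cite{F} and Kolyada \cite{K}.

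Section~\ref{sec_pre} collects the facts we need about Lorentz norms and the geometry of the vector fields. Section~\ref{sec_model} shows in a planar example why data can be deleted, and Section~\ref{sec_holes} proves this in general. The three theorems are proved in Section~\ref{sec_proofs}.

\section{Preliminaries}\label{sec_pre}

We write $|A|$ for Lebesgue measure, $p'=p/(p-1)$, and $\B_\sigma$ for the open Euclidean ball of radius $\sigma$ about $0$. For $1<q<\infty$,
\[
\|g\|_{L^{q,1}(K)}=q\int_0^\infty|\{x\in K:|g(x)|>\lambda\}|^{1/q}\dif\lambda
\]
is a norm, and it is lower semicontinuous under convergence almost everywhere. If $1\le p<q$, Chebyshev's inequality for $\lambda<\|g\|_{L^\infty}$ gives
\begin{equation}\label{interp}
\|g\|_{L^{q,1}}\le C\|g\|_{L^p}^{p/q}\|g\|_{L^\infty}^{1-p/q}.
\end{equation}

The set $\{x:Q(x)\le Q\}$ is open. After shrinking $\Omega$ we may therefore assume that $Q(x)\le Q$ on $\Omega$. From now on $K$ is an arbitrary compact subset of $\Omega$. Let $W_1,\dots,W_\ell$ be all the commutators of degree at most $Q$, and let $\kappa_i$ be the degree of $W_i$. They span $\R^n$ at each point, and $[W_i,W_j]$ is a combination, with smooth coefficients, of those $W_k$ with $\kappa_k\le\kappa_i+\kappa_j$.

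Let $\rho(x,y)$ be the infimum of the $r>0$ for which $x$ and $y$ are joined by an absolutely continuous path $\gamma:[0,1]\to\Omega$ with
\[
\gamma'(\tau)=\sum_{i=1}^\ell a_i(\tau)\,r^{\kappa_i}W_i(\gamma(\tau)),\qquad|a_i|\le1 .
\]
This is a distance on each component of $\Omega$, and it induces the usual topology. We denote its open balls by $B(x,r)$. For $x\in K$ and small $r$ they have Euclidean diameter at most $Cr$. We use the following theorem of Nagel, Stein and Wainger \cite{NSW}; for its formulation with scaling maps see \cite{Str,SS}.

\begin{proposition}\label{prop_nsw}
There are positive constants $r_*,c_0,C_0,C_1,\dots$ such that the following holds for all $x\in K$ and $0<r\le r_*$.
\begin{enumerate}
\item[(i)] $|B(x,2r)|\le C_0|B(x,r)|$ and $|B(x,r)|\ge c_0r^Q$.
\item[(ii)] There is a diffeomorphism $\Phi=\Phi_{x,r}$ of $\B_1$ onto an open subset of $B(x,r)$, with $\Phi(0)=x$, such that
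\[
\widehat W_i=\Phi^*(r^{\kappa_i}W_i)\qquad\text{and}\qquad J=\frac{|\det D\Phi|}{|B(x,r)|}
\]
are bounded by $C_k$ in $C^k(\B_1)$ for every $k$. Moreover, $J\ge c_0$ and $\max|\det(\widehat W_{i_1},\dots,\widehat W_{i_n})|\ge c_0$ at every point of $\B_1$.
\end{enumerate}
\end{proposition}

The bounds on the derivatives of $J$ follow from the other assertions and the identity $\dv(J\widehat W_i)=r^{\kappa_i}J\,(\dv W_i)\circ\Phi$. In the kinetic case the proposition is elementary: up to a fixed Euclidean dilation, $\Phi$ is the map $(\tau,y,w)\mapsto(t+r^2\tau,\ x+r^2\tau v+r^3y,\ v+rw)$.

We need two consequences of (ii). A vector $h$ is at each point a combination of the $\widehat W_i$ with coefficients $O(|h|)$. Following a segment, we get
\begin{equation}\label{holder}
\rho(\Phi(y),\Phi(y'))\le Cr|y-y'|^{1/Q}\qquad(y,y'\in\B_1).
\end{equation}
Next, a path as above with parameter $\lambda r\le r$ has Euclidean speed $O(\lambda)$ in the chart. Hence there is $c_1\in(0,1)$ such that
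\begin{equation}\label{small}
B(\Phi(y),\lambda r)\subset\Phi\bigl(y+\B_{\lambda/(4c_1)}\bigr)\qquad(y\in\B_{1/2},\ 0<\lambda\le c_1).
\end{equation}

Put $r_j=2^{-j}$, and fix integers $j_0\ge0$ and $a\ge0$ with $32r_{j_0}\le r_*$ and $2^ac_1\ge4$. For $j\ge j_0$ let $\N_j$ be a maximal subset of $K$ whose points have mutual distances at least $r_j$. The balls $B(z,r_j)$, $z\in\N_j$, cover $K$. By the doubling property there is $D>0$ such that
\begin{equation}\label{count}
\#\bigl(\N_j\cap B(x,r)\bigr)\le C(r/r_j)^D\qquad(x\in K,\ r_j\le r\le8r_{j_0}).
\end{equation}

We call $(f,S_0,\dots,S_m)$ \emph{admissible} if these functions belong to $C_c^\infty(\Omega)$ and satisfy \eqref{drift}, and if $f$ is supported in $K$. We then denote by $\E$ the sum in parentheses in \eqref{main}, and we set
\[
\mu=\sum_{\alpha=1}^m\bigl(|X_\alpha f|+|S_\alpha|\bigr)\dif x,\qquad
e_j(z)=\frac1{r_j}\min_{c\in\R}\int_{B(z,4r_j)}|f-c|\quad(z\in\N_j).
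\]
Let $c_j(z)$ be a constant that attains this minimum. Unless stated otherwise, constants $C$ do not depend on the admissible functions.

\section{A model computation in the plane}\label{sec_model}

This section is not used later, but it shows the mechanism without any compactness. Let $I=(0,1)$, and let $f$ and $S$ be smooth functions of $(t,v)\in\R^2$ with $\partial_tf=\partial_vS$. Let $F\subset I^2$ be an open set whose projections $A_t$ and $A_v$ on the two axes have length at most $1/6$. We can choose $v_0\in(0,\frac13)\setminus A_v$ and $v_1\in(\frac23,1)\setminus A_v$ with
\[
\int_I\bigl(|S(t,v_0)|+|S(t,v_1)|\bigr)\dif t\le6\int_{I^2\setminus F}|S| .
\]
The mean $\bar f(t)$ of $f(t,\cdot)$ over $(v_0,v_1)$ has derivative $(S(t,v_1)-S(t,v_0))/(v_1-v_0)$. Also $|f(t,v)-\bar f(t)|\le\int_I|\partial_vf(t,\cdot)|$. Therefore
\[
\int_{(I\setminus A_t)\times I}|f-\bar f(0)|\le\int_{I^2\setminus F}\bigl(|\partial_vf|+18|S|\bigr).
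\]
The right-hand side does not see $F$, for two different reasons. The derivative $\partial_vf$ was integrated only along lines that miss $F$. The flux $S$ was paired with the derivative of a test function that is locally constant on $F$.

\section{Removable sets and a Poincar\'e inequality with holes}\label{sec_holes}

We say that $F\subset\Omega$ has \emph{size at most $L$} if it is a finite, possibly empty, union of $\rho$-balls whose radii sum to at most $L$. For $j\ge j_0+a$ and $z\in\N_j$ put
\[
R_j=r_{j-a},\qquad
T_j(z)=\sum_{i\ge j-a}2^{-(i-j)/2}\sum_{w\in\N_i\cap B(z,2R_j)}e_i(w).
\]
The quantity $T_j(z)$ collects the oscillations of $f$ near $z$ at comparable and finer scales. It will be absorbed in Section~\ref{sec_proofs}.

\begin{lemma}[Poincar\'e inequality with holes]\label{lem_holes}
For every $\theta>0$ there is $\varepsilon\in(0,1)$ such that
\[
e_j(z)\le\theta\,T_j(z)+\frac1\varepsilon\Bigl(\mu\bigl(B(z,R_j)\setminus F\bigr)+r_j\int_{B(z,R_j)}|S_0|\Bigr)
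\]
for all admissible functions, all $j\ge j_0+a$, all $z\in\N_j$ and all sets $F$ of size at most $\varepsilon r_j$.
\end{lemma}

We deduce this from a Euclidean statement, whose two parts correspond to the two observations of Section~\ref{sec_model}. It assumes no bound on the data inside $F_k$.

\begin{lemma}\label{lem_rem}
Let $U\subset\R^n$ be a Euclidean ball, where $n\ge2$. Let $u_k$ be smooth functions with $u_k\to u$ in $L^1(U)$, and let $Z_k$ be vector fields with $Z_k\to Z$ in $C^\infty(\overline U)$. Let $F_k$ be finite unions of Euclidean balls, the sum of whose radii tends to $0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\int_{U\setminus F_k}|Z_ku_k|\to0$;
\item[(b)] $Z_ku_k=\sigma_k+\dv G_k$, where $\sigma_k$ and $G_k$ are smooth and $\int_U|\sigma_k|+\int_{U\setminus F_k}|G_k|\to0$.
\end{enumerate}
Then $Zu=0$ in the sense of distributions on $U$.
\end{lemma}

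\begin{proof}
We must show that $\int u\dv(\psi Z)=0$ for $\psi\in C_c^\infty(U)$. We use the fact that $\int u_kb_k\to\int ub$ whenever the functions $b_k$ are uniformly bounded and converge to $b$ in measure.

Assume (a), and let $y_0\in U$ satisfy $Z(y_0)\ne0$. Take a hyperplane through $y_0$ transversal to $Z(y_0)$ and a nonconstant affine function on it, which exists because $n\ge2$. Extend this function so that it is constant along the integral curves of $Z_k$. By the smooth dependence of flows on the field and the inverse function theorem, we obtain for large $k$ smooth functions $\varphi_k$ on a fixed ball $U'$ about $y_0$. They satisfy $Z_k\varphi_k=0$ and converge in $C^1(U')$. If $U'$ is small enough, their derivatives in some fixed direction are bounded below by a positive constant. Fubini's theorem then gives
\begin{equation}\label{tube}
|\{y\in U':\varphi_k(y)\in A\}|\le C|A|\qquad\text{for Borel sets }A\subset\R .
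\end{equation}

The set $\varphi_k(U'\cap F_k)$ is a finite union of intervals whose total length tends to $0$. Choose smooth functions $\chi_k:\R\to[0,1]$ that vanish on it and satisfy $|\{\chi_k\ne1\}|\to0$. If $\psi\in C_c^\infty(U')$, then $\psi_k=\psi\,\chi_k(\varphi_k)$ vanishes on $F_k$. By \eqref{tube},
\[
\dv(\psi_kZ_k)=\chi_k(\varphi_k)\dv(\psi Z_k)\longrightarrow\dv(\psi Z)
\]
boundedly and in measure. Hence $\int u\dv(\psi Z)=-\lim\int\psi_kZ_ku_k=0$. This proves that $Zu=0$ on the open set $\{Z\ne0\}$.

To treat the zeros of $Z$, let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$. Put $\chi_\delta=\chi(|Z|^2/\delta^2)$. For any $\psi\in C_c^\infty(U)$ we have shown that $\int u\dv(\psi\chi_\delta Z)=0$. The function $Z\chi_\delta$ vanishes outside $\{\delta\le|Z|\le2\delta\}$, and on that set it is bounded by $C|Z|^2|DZ|/\delta^2\le C$. As $\delta\to0$, dominated convergence gives
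\[
\int_{\{Z\ne0\}}u\dv(\psi Z)=0 .
\]
The derivatives of the smooth field $\psi Z$ vanish almost everywhere on $\{Z=0\}$. This completes case (a).

Assume (b). Let $A_k^i$ be the projection of $F_k$ on the $i$-th coordinate axis, so that $|A_k^i|\to0$. Define
\[
\Theta_k(y)=\Bigl(y_i-\int_0^{y_i}\mathbf 1_{A_k^i}\Bigr)_{1\le i\le n},\qquad\psi_k=\psi\circ\Theta_k .
\]
The maps $\Theta_k$ converge uniformly to the identity. Thus $\psi_k\to\psi$ uniformly, and for large $k$ the Lipschitz function $\psi_k$ has compact support in $U$. Almost everywhere,
\[
\partial_i\psi_k(y)=(\partial_i\psi)(\Theta_k(y))\,\bigl(1-\mathbf 1_{A_k^i}(y_i)\bigr).
\]
So $\nabla\psi_k$ is uniformly bounded, converges to $\nabla\psi$ in measure, and vanishes almost everywhere on $F_k$. It follows that
\[
\int u\dv(\psi Z)=\lim\int u_k\dv(\psi_kZ_k)
=\lim\Bigl(\int_{U\setminus F_k}G_k\cdot\nabla\psi_k-\int_U\sigma_k\psi_k\Bigr)=0 .\qedhere
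\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_holes}]
Fix $\theta$, and suppose that the inequality fails with $\varepsilon=1/k$ for every $k\ge2$. The functions $f,S_\alpha$ and the objects $j,z,F$ then depend on $k$, which we omit from the notation. Write $R=R_j$, $V=|B(z,R)|$ and $\Phi=\Phi_{z,R}$. Since $e_j(z)>0$, we may multiply the functions by a constant so that $e_j(z)=V/R$. The failure of the inequality gives
\begin{equation}\label{fail}
T_j(z)\le\frac V{\theta R},\qquad
\frac RV\,\mu\bigl(B(z,R)\setminus F\bigr)\le\frac1k,\qquad
\frac{R^2}V\int_{B(z,R)}|S_0|\le\frac{2^a}k .
\end{equation}
Choose $z'\in\N_{j-a}\cap B(z,R)$, and set $u_k=f\circ\Phi-c_{j-a}(z')$ on $\B_1$.

\smallskip
\emph{Step 1: a subsequence of $u_k$ has a nonconstant limit in $L^1(\B_{1/3})$.}
Since $\Phi(\B_1)\subset B(z',4R)$ and $|\det D\Phi|\ge c_0V$,
\begin{equation}\label{bounded}
\int_{\B_1}|u_k|\le\frac{R\,e_{j-a}(z')}{c_0V}\le\frac{R\,T_j(z)}{c_0V}\le\frac1{c_0\theta}.
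\end{equation}
By \eqref{small} and the choice of $a$ we have $B(z,4r_j)\subset\Phi(\B_{1/4})$. Hence
\begin{equation}\label{nonconst}
\min_{c\in\R}\int_{\B_{1/4}}|u_k-c|\ge\frac{r_je_j(z)}{C_0V}=\frac{2^{-a}}{C_0}.
\end{equation}

Let $l\ge0$ and $i=j+l$. By \eqref{holder} there is $\delta_l\in(0,\frac12)$, independent of $k$, such that $\rho(\Phi(y),\Phi(y+h))\le r_i$ for $y\in\B_{1/2}$ and $|h|\le\delta_l$. If $u_k(y+h)\ne u_k(y)$, then one of the points $\Phi(y)$, $\Phi(y+h)$ lies in $K$. Both then lie in $B(w,4r_i)$ for some $w\in\N_i\cap B(z,2R)$. Comparing both values of $f$ with $c_i(w)$, we obtain
\[
\int_{\B_{1/2}}|u_k(y+h)-u_k(y)|\dif y
\le\frac{2r_i}{c_0V}\sum_{w\in\N_i\cap B(z,2R)}e_i(w)
\le\frac{2r_i\,2^{l/2}}{c_0V}\,T_j(z)\le\frac{2^{1-l/2}}{c_0\theta}.
\]
By this estimate, \eqref{bounded} and the Kolmogorov--Riesz theorem, a subsequence of $u_k$ converges in $L^1(\B_{1/3})$ to a function $u$. By \eqref{nonconst}, $u$ is not constant.

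\smallskip
\emph{Step 2: the limit is constant.}
Write $\widehat X_0^k=\Phi^*(R^2X_0)$ and $\widehat X_\alpha^k=\Phi^*(RX_\alpha)$ for $\alpha\ge1$, and let $J_k$ be the normalized Jacobian. Along a further subsequence they converge in $C^\infty(\overline{\B_{1/3}})$ to fields $\widehat X_\alpha$ and to a function $J\ge c_0$. Degrees add under brackets, so each $\widehat W_i$ is the corresponding commutator of the $\widehat X_\alpha^k$. By Proposition~\ref{prop_nsw}(ii), the commutators of $\widehat X_0,\dots,\widehat X_m$ span $\R^n$ at each point of $\B_{1/3}$.

A ball of radius $r$ that contains $\Phi(y)$ lies in $B(\Phi(y),2r)$. By \eqref{small}, for large $k$ the set $\B_{1/3}\cap\Phi^{-1}(F)$ is therefore contained in a finite union $F_k$ of Euclidean balls whose radii sum to $O(1/k)$.

For $\alpha\ge1$ we have $\widehat X_\alpha^ku_k=R\,(X_\alpha f)\circ\Phi$. By \eqref{fail}, its norm in $L^1(\B_{1/3}\setminus F_k)$ is $O(1/k)$. Lemma~\ref{lem_rem}(a) gives $\widehat X_\alpha u=0$.

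Changing variables in the weak form of \eqref{drift}, we find $J_k\widehat X_0^ku_k=\sigma_k+\dv G_k$, where
\[
\sigma_k=J_kR^2\,(S_0\circ\Phi),\qquad
G_k=-\sum_{\alpha=1}^mJ_kR\,(S_\alpha\circ\Phi)\,\widehat X_\alpha^k .
\]
By \eqref{fail}, Lemma~\ref{lem_rem}(b) applies with $Z_k=J_k\widehat X_0^k$. It gives $J\widehat X_0u=0$, and so $\widehat X_0u=0$.

Thus every commutator of $\widehat X_0,\dots,\widehat X_m$ annihilates the distribution $u$. Hence $\nabla u=0$ on $\B_{1/3}$, which contradicts Step~1.
\end{proof}

\section{Proofs of the Main Results}\label{sec_proofs}

\subsection{Summation over the scales}

We first choose the holes.

\begin{lemma}\label{lem_sum}
Let $1<p<\infty$ and $0<\varepsilon<1$. For every finite positive measure $\mu$ on $\Omega$ there are sets $F_j$ of size at most $\varepsilon r_j$ such that
\[
\sum_{j\ge j_0+a}\Bigl(\sum_{z\in\N_j}\mu\bigl(B(z,R_j)\setminus F_j\bigr)^p\Bigr)^{1/p}\le C_{p,\varepsilon}\,\mu(\Omega).
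\]
\end{lemma}

\begin{proof}
We may assume that $\mu(\Omega)=1$. Let $M(L)$ be the infimum of $\mu(\Omega\setminus F)$ over the sets $F$ of size at most $L$. The function $M$ is nonincreasing and takes values in $[0,1]$. Choose $F_j$ of size at most $\varepsilon r_j$ with
\[
\mu(\Omega\setminus F_j)\le M(\varepsilon r_j)+2^{-j}.
\]

Fix $j$. List the numbers $\mu(B(z,R_j)\setminus F_j)$, $z\in\N_j$, as $b_1\ge b_2\ge\cdots$, and continue the list with zeros. Let $G$ be the union of the balls corresponding to the first $2^k$ entries. These balls have bounded overlap by \eqref{count}, and $F_j\cup G$ has size at most $2^{k+1}R_j$. Therefore
\[
2^kb_{2^k}\le C\mu(G\setminus F_j)\le C\bigl(M(\varepsilon r_j)+2^{-j}-M(2^{k+1}R_j)\bigr).
\]
Splitting the list into dyadic blocks, we get
\[
\Bigl(\sum_lb_l^p\Bigr)^{1/p}\le\sum_{k\ge0}2^{k/p}b_{2^k}
\le C\sum_{k\ge0}2^{-k/p'}\bigl(M(\varepsilon r_j)-M(2^{k+1}R_j)+2^{-j}\bigr).
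\]
Put $N_k=k+1+a+\lceil\log_2(1/\varepsilon)\rceil$. Then $2^{k+1}R_j\le\varepsilon r_{j-N_k}$, and telescoping gives
\[
\sum_j\bigl(M(\varepsilon r_j)-M(2^{k+1}R_j)\bigr)\le\sum_{j\in\mathbb Z}\bigl(M(\varepsilon r_j)-M(\varepsilon r_{j-N_k})\bigr)\le N_k .
\]
The lemma follows, because $\sum_k2^{-k/p'}(N_k+2)<\infty$.
\end{proof}

All three theorems come from the next estimate.

\begin{proposition}\label{prop_osc}
Let $1<p<\infty$ and $E_j=\bigl(\sum_{z\in\N_j}e_j(z)^p\bigr)^{1/p}$. For all admissible functions,
\[
\sum_{j\ge j_0}E_j\le C_p\,\E .
\]
\end{proposition}

\begin{proof}
The $\ell^p$ norms decrease as $p$ increases, so we may assume that $D/p'\le1/4$.

The sum $\Sigma=\sum_{j\ge j_0}E_j$ is finite. Indeed, $f$ is Lipschitz, so $e_j(z)\le C_f|B(z,4r_j)|$. These balls have bounded overlap, lie in a fixed bounded set and have measure $O(r_j^n)$. Hence $E_j\le C_fr_j^{n/p'}$.

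Let $j\ge j_0+a$ and $i\ge j-a$. By \eqref{count}, the inner sum in $T_j(z)$ has at most $C2^{D(i-j)}$ terms, and each $w\in\N_i$ occurs in it for at most $C$ points $z\in\N_j$. The inequalities of H\"older and Minkowski give
\[
\Bigl(\sum_{z\in\N_j}T_j(z)^p\Bigr)^{1/p}\le C\sum_{i\ge j-a}2^{-(i-j)/2}\,2^{D(i-j)/p'}E_i
\le C\sum_{i\ge j-a}2^{-(i-j)/4}E_i .
\]
The sum of the right-hand side over $j\ge j_0+a$ is at most $C_*\Sigma$, with $C_*$ independent of $f$.

Let $\varepsilon$ be given by Lemma~\ref{lem_holes} for $\theta=1/(2C_*)$, and let $F_j$ be given by Lemma~\ref{lem_sum}. Apply Lemma~\ref{lem_holes} with $F=F_j$, take the $\ell^p$ norm in $z$ and sum over $j$. For the term with $S_0$ we bound the $\ell^p$ norm by the $\ell^1$ norm and use bounded overlap. The result is
\[
\sum_{j\ge j_0+a}E_j\le\frac12\Sigma+C\mu(\Omega)+C\sum_{j\ge j_0+a}r_j\|S_0\|_{L^1}\le\frac12\Sigma+C\E .
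\]
Each of the $a$ remaining terms satisfies $E_j\le Cr_j^{-1}\|f\|_{L^1}\le C\E$. Thus $\Sigma\le\frac12\Sigma+C\E$, and we conclude because $\Sigma$ is finite.
\end{proof}

\subsection{H\"ormander vector fields}\label{sec_hor}

\begin{proof}[Proof of Theorem~\ref{thm_hor}]
Let $q=Q/(Q-1)$, fix $p\in(1,q)$ and put $s=1-Q/p'$.

\smallskip
\emph{Step 1: admissible functions.}
For $x\in K$, let $z_j(x)$ be the first point of $\N_j\cap B(x,r_j)$ in a fixed enumeration of $\N_j$. Define on $K$
\[
f_j(x)=c_j(z_j(x)),\qquad g_j(x)=\frac{r_j\,e_j(z_j(x))}{|B(z_j(x),r_j)|}.
\]
The constant $c_j(z)$ lies between the infimum and the supremum of $f$ on $B(z,4r_j)$, so $f_j\to f$ uniformly on $K$. Also $\|f_{j_0}\|_{L^\infty}\le C\|f\|_{L^1}$. Since $|B(z,r_j)|\ge c_0r_j^Q$,
\begin{equation}\label{gj}
\|g_j\|_{L^p(K)}\le Cr_j^{s}E_j,\qquad\|g_j\|_{L^\infty(K)}\le Cr_j^{1-Q}E_j .
\end{equation}

Let $x,x'\in K$ satisfy $\rho(x,x')\le r_{j+1}$, and put $z=z_j(x)$ and $w=z_{j+1}(x')$. Then $\rho(z,w)<2r_j$. The ball $B'=B(w,4r_{j+1})$ therefore lies in $B(z,4r_j)$, and $|B(z,r_j)|\le C_0|B'|$. By the minimality of $c_{j+1}(w)$,
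\[
|B'|\,|c_{j+1}(w)-c_j(z)|\le2\int_{B'}|f-c_j(z)|\le2r_je_j(z).
\]
We have proved that
\begin{equation}\label{step}
|f_{j+1}(x')-f_j(x)|\le Cg_j(x)\qquad\bigl(x,x'\in K,\ \rho(x,x')\le r_{j+1}\bigr).
\end{equation}

Insert \eqref{gj} into \eqref{interp}. The resulting power of $r_j$ is $1-Q+Q/q=0$, so $\|g_j\|_{L^{q,1}(K)}\le CE_j$. By \eqref{step} with $x'=x$ and Proposition~\ref{prop_osc},
\[
\|f\|_{L^{q,1}(K)}\le\|f_{j_0}\|_{L^{q,1}(K)}+C\sum_{j\ge j_0}E_j\le C\E .
\]

\smallskip
\emph{Step 2: approximation.}
Let $f$ and $S_\alpha$ be as in the theorem, and again denote by $\E$ the sum in \eqref{main}. Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $K$. Then $X_\alpha(\chi f)=\chi X_\alpha f+fX_\alpha\chi$ and
\[
X_0(\chi f)=\Bigl(\chi S_0+fX_0\chi+\sum_{\alpha=1}^m(X_\alpha\chi)S_\alpha\Bigr)+\sum_{\alpha=1}^mX_\alpha^*(\chi S_\alpha).
\]
Let $\eta_\delta$ be a standard mollifier. For a smooth field $X$ and a finite measure $\nu$ carried by the support of $\chi$, Friedrichs' commutator is
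\[
\bigl(X(\eta_\delta*\nu)-\eta_\delta*X\nu\bigr)(x)
=\int\Bigl((X(x)-X(y))\cdot\nabla\eta_\delta(x-y)+\eta_\delta(x-y)\dv X(y)\Bigr)\dif\nu(y).
\]
Its $L^1$ norm is at most $C\|\nu\|_\M$, uniformly for small $\delta$. The same bound holds with $X^*=-X-\dv X$ in place of $X$.

Put $f^\delta=\eta_\delta*(\chi f)$ and $S_\alpha^\delta=\eta_\delta*(\chi S_\alpha)$ for $\alpha\ge1$, and define $S_0^\delta$ by \eqref{drift}. These functions are admissible for a fixed compact neighbourhood of the support of $\chi$. By the commutator bounds, their sum in \eqref{main} is at most $C\E$. Step~1, applied to this larger compact set, gives $\|f^\delta\|_{L^{q,1}(K)}\le C\E$. Since $f^\delta\to f$ almost everywhere on $K$, the theorem follows.
\end{proof}

\subsection{The kinetic estimates}\label{sec_kin}

Take $\Omega=\R^{1+2d}$, $X_0=Y$ and $X_\alpha=\partial_{v_\alpha}$. Up to sign, the only other nonzero commutators are $[X_\alpha,X_0]=\partial_{x_\alpha}$, of degree $3$. The homogeneous dimension is thus $2+d+3d=Q$ at every point. Equation \eqref{kin} is \eqref{drift} with $S_0=0$ and $(S_1,\dots,S_d)=-S$.

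Let $\delta_R(t,x,v)=(R^2t,R^3x,Rv)$ and $f_R=f\circ\delta_R$. Then $f_R$ solves \eqref{kin} with flux $S_R=R\,S\circ\delta_R$, the composition being taken in the sense of distributions. We have
\begin{equation}\label{scaling}
\|f_R\|_{L^1}+\|\nabla_vf_R\|_\M+\|S_R\|_\M
=R^{1-Q}\bigl(R^{-1}\|f\|_{L^1}+\|\nabla_vf\|_\M+\|S\|_\M\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_kin}]
Let $q=Q/(Q-1)$ and let $K$ be the closed Euclidean unit ball. Then $\|f_R\|_{L^{q,1}(K)}=R^{1-Q}\|f\|_{L^{q,1}(\delta_RK)}$. Apply Theorem~\ref{thm_hor} to $f_R$, use \eqref{scaling} and let $R\to\infty$. This gives
\[
\|f\|_{L^{q,1}}\le C\bigl(\|\nabla_vf\|_\M+\|S\|_\M\bigr).
\]
For $\lambda>0$, the function $f(\lambda t,\lambda x,v)$ solves \eqref{kin} with flux $\lambda S(\lambda t,\lambda x,v)$. Applied to this function, the last inequality reads
\[
\|f\|_{L^{q,1}}\le C\lambda^{-\frac{d+1}Q}\bigl(\|\nabla_vf\|_\M+\lambda\|S\|_\M\bigr).
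\]
Taking the infimum over $\lambda$ proves the theorem.
\end{proof}

We now check that the target is optimal. For any nonzero $g\in C_c^\infty(\R^{1+2d})$, the nonzero function $f=\partial_{v_1}^2g$ satisfies $Yf=\partial_{v_1}(\partial_{v_1}Yg-2\partial_{x_1}g)$. Suppose that Theorem~\ref{thm_kin} holds with a rearrangement-invariant Banach function space $\mathcal X$ on the left. Testing it on the dilates $f_R$ gives $\|\mathbf 1_A\|_{\mathcal X}\le C|A|^{1/q}$ for all sets $A$ of finite measure. By the layer-cake formula, $L^{q,1}\subset\mathcal X$.

\begin{proof}[Proof of Theorem~\ref{thm_reg}]
Let $K=\overline{\B_3}$. Suppose first that $f$ belongs to an admissible family and is supported in $\B_2$. Let $j\ge j_0$ and $|h|\le r_{j+1}^3$. The points $\zeta=(t,x,v)$ and $\zeta'=(t,x+h,v)$ satisfy $\rho(\zeta,\zeta')\le r_{j+1}$, and $f(\zeta')=f(\zeta)=0$ unless both lie in $K$. If both do, \eqref{step} gives
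\[
|f(\zeta')-f(\zeta)|\le C\sum_{i\ge j}\bigl(g_i(\zeta)+g_i(\zeta')\bigr).
\]
By \eqref{gj}, we obtain $\omega_p(f,r_{j+1})\le C\sum_{i\ge j}r_i^sE_i$. Put $\bar r=r_{j_0+1}$. Since $s>0$, Proposition~\ref{prop_osc} yields
\begin{equation}\label{localreg}
\int_0^{\bar r}\frac{\omega_p(f,r)}{r^s}\frac{\dif r}r
\le C\sum_{j\ge j_0}\sum_{i\ge j}2^{-s(i-j)}E_i\le C\E .
\end{equation}

Now let $f$ be as in the theorem, and fix $\chi\in C_c^\infty(\B_2)$ equal to $1$ on $\B_1$. By the approximation of Section~\ref{sec_hor} and Fatou's lemma, \eqref{localreg} holds for $\chi f_R$, with the left-hand side of \eqref{scaling} in place of $\E$. Write $\chi_R=\chi\circ\delta_R^{-1}$. Then $\omega_p(\chi f_R,r)=R^{-Q/p}\omega_p(\chi_Rf,Rr)$, and $s-Q/p=1-Q$. Hence
\[
\int_0^{R\bar r}\frac{\omega_p(\chi_Rf,r)}{r^s}\frac{\dif r}r
\le C\bigl(R^{-1}\|f\|_{L^1}+\|\nabla_vf\|_\M+\|S\|_\M\bigr).
\]
As $R\to\infty$ we have $\chi_Rf\to f$ pointwise, and Fatou's lemma completes the proof.
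\end{proof}

\end{document}
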